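\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand\fg{\mathfrak g}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fn{\mathfrak n}
\newcommand\fs{\mathfrak s}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cZ{\mathcal Z}
\newcommand\bX{\mathbf X}
\newcommand\bE{\mathbf E}
\newcommand\be{\mathbf e}
\newcommand\bbR{\mathbb R}
\newcommand\bbP{\mathbb P}
\newcommand\bbZ{\mathbb Z}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\im{\operatorname{im}}
\newcommand\id{\mathrm{id}}
\newcommand\wt{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
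\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[One-jet determinacy and linearization]{One-jet determinacy and linearization of symmetries of parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symmetries and local automorphisms of any non-flat analytic parabolic geometry with simple model group are 1-jet determined at every point. For smooth geometries, a nonzero symmetry with vanishing 1-jet at $x$ forces the curvature to vanish to infinite order at $x$, and identically on an open set with $x$ in its closure. In particular, this proves a conjecture of Kruglikov and The. Neither regularity nor normality is needed. We also obtain analytic normal forms at arbitrary fixed points. For example, in every signature, a conformal vector field of a non-flat analytic conformal structure is linearizable at each of its zeros.
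\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions about a geometric structure is how much of a symmetry has to be known at one point in order to know it everywhere.

\begin{defn}
A family of vector fields, or of germs of diffeomorphisms, on a manifold $M$ is \emph{$k$-jet determined at $x\in M$} if distinct members of the family have distinct $k$-jets at $x$.
\end{defn}

Isometries and affine transformations are 1-jet determined. For the flat models of CR, projective and conformal geometry the 2-jet is required, but curvature tends to make it superfluous. Beloshapka and Loboda \cite{B,L} proved that automorphisms of a non-spherical analytic Levi-nondegenerate hypersurface are 1-jet determined. A projective structure is flat near a point at which a nonzero symmetry has vanishing 1-jet, by Nagano--Ochiai \cite{NO} and \v{C}ap--Melnick \cite{CMb}. For conformal structures, Frances and Melnick \cite{FM} showed that such a point lies in the closure of a flat open set.

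These are all examples of \emph{parabolic geometries} \cite{CS}, that is, Cartan geometries $(\cG\stackrel{\pi}{\to}M,\omega)$ of type $(G,P)$ with $G$ semisimple and $P\subsetneq G$ parabolic. We write $\kappa$ for the curvature and $\fg=\fg^{-\nu}\supset\dots\supset\fg^\nu$ for the filtration defined by $\fp=\fg^0$, with nilradical $\fp_+=\fg^1$. If a symmetry $\bX=\pi_*\xi$ vanishes at $x=\pi(u)$, its \emph{isotropy} is $\omega_u(\xi)\in\fp$. The fixed point is of \emph{higher order} if the isotropy lies in $\fp_+$.

The general study of such points was begun by \v{C}ap and Melnick \cite{CMa}. For $|1|$-graded geometries, Melnick and Neusser \cite{MN} proved that $\kappa(x)=0$, and found a flat open set when the isotropy lies in an open or a minimal orbit. Erickson \cite{Er} has treated classes of isolated higher-order fixed points of single automorphisms, with no curvature normalization.

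The work closest to ours is that of Kruglikov and The \cite{KT}. For regular, normal geometries with $G$ simple, they showed that $j^1_x\bX=0$ exactly when the isotropy lies in the top slot $\fg^\nu$, and that symmetries are 1-jet determined wherever the harmonic curvature is nonzero. For non-flat analytic geometries they obtained 1-jet determinacy at all points provided that the geometry is torsion-free or $\fg^\nu$ has only one nonzero $P$-orbit. They also excluded isotropy in the open orbit of $\fg^\nu$, apart from two infinite families of types. Finally, they conjectured that $\bX\neq0$ and $j^1_x\bX=0$ always imply $\kappa(x)=0$ \cite[\S7.1]{KT}. Our first result removes all of these restrictions and proves the conjecture in a stronger form.

\begin{thm}\label{T:A}
Consider a smooth parabolic geometry of type $(G,P)$ with $G$ simple. Suppose that it has a symmetry $\bX\ne0$ with $j^1_x\bX=0$, or a local automorphism whose germ at $x$ is not the identity but has the 1-jet of the identity. Then:
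\begin{enumerate}
\item[(i)] $\kappa$ vanishes to infinite order at $x$;
\item[(ii)] the geometry is flat on an open set $U\subset M$ with $x\in\overline U$.
\end{enumerate}
Hence symmetries and local automorphisms are 1-jet determined at every point of $M$ if the geometry is analytic and not flat, or more generally if it has no nonempty flat open set.
\end{thm}

Products with a flat factor show that $G$ must be assumed simple. An example of Frances \cite[\S6]{Fr1} shows that $U$ cannot in general be a neighbourhood of $x$.

Part (i) is a special case of a constraint on \emph{every} isotropy.

\begin{thm}\label{T:B}
Consider a smooth parabolic geometry of type $(G,P)$, and let $x=\pi(u)$.
\begin{enumerate}
\item[(i)] If $j^\infty_x\kappa\neq0$, there is a parabolic subalgebra $\fq$ with $\fp\subseteq\fq\subsetneq\fg$ such that the isotropy at $u$ of each symmetry vanishing at $x$ lies in some Levi subalgebra of $\fq$.
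\item[(ii)] If $j^\infty_x\kappa\neq0$ and $\fp$ is a maximal parabolic subalgebra, then each symmetry vanishing at $x$ and each local automorphism fixing $x$ is linear in suitable coordinates. Moreover, $x$ is not a higher-order fixed point of any nonzero symmetry.
\item[(iii)] If the geometry is analytic, then each symmetry vanishing at $x$ and each local automorphism fixing $x$ is analytically conjugate near $x$ to its isotropy, acting on $G/P$ near the origin.
\end{enumerate}
\end{thm}

Maximality is meant over $\bbR$. Thus (ii) applies to conformal, projective, c-projective, almost Grassmannian, quaternionic contact and hypersurface-type CR structures, and to $(2,3,5)$-distributions, among others. Frances \cite{Fr2} and Frances--Melnick \cite[Question 1.1]{FM} asked whether a conformal vector field is always conjugate to its isotropy near a zero. For analytic metrics this was proved in \cite{FM} in Lorentzian signature, and in any signature when the linear part is semisimple. Theorem \ref{T:B} answers the analytic question completely.

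Finally, we determine exactly which nilpotent isotropies force a flat open set. For nilpotent $E\in\fg$ put
\[
\fn(E)=\sum_{j\ge1}\ker(\ad E)^j\cap\im(\ad E)^j .
\]
This is the sum of the positive eigenspaces of $\ad H$, for any $\fsl_2$-triple $(E,H,F)$. We call a nonzero nilpotent $E\in\fp$ \emph{attracting} if $\fn(E)\subset\fp$. Every nonzero $E\in\fg^\nu$ is attracting, since $\fn(E)\subset[E,\fg]\subset\fp$.

\begin{thm}\label{T:C}
Let $G$ be simple and let $0\ne E\in\fp$ be nilpotent.
\begin{enumerate}
\item[(i)] If $E$ is attracting, then any smooth geometry of type $(G,P)$ having a local automorphism with isotropy $e^E$ over $x$ satisfies both conclusions of Theorem \ref{T:A}.
\item[(ii)] If $E$ is not attracting, there is a smooth geometry of type $(G,P)$ (not necessarily regular or normal) which has a symmetry with isotropy $E$ and has no nonempty flat open set.
\end{enumerate}
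\end{thm}

The proofs use no classification and no harmonic curvature. The directions that annihilate $\kappa$ to infinite order form a parabolic subalgebra $\fq\supseteq\fp$. By wedging derivatives of $\kappa$ we build an invariant volume form on $\fg/\fq$ with values in a tractor bundle. An $\fsl_2$-calculation shows that such a form can exist only if the isotropy lies in a Levi factor of $\fq$.

Several ingredients have precedents. Iterated fundamental derivatives were applied to this problem in \cite{KT}. The use of the algebraic stabilizer of the curvature jets follows \cite{Me,FM}. The subalgebra $\fq$ is a formal version of the one in \v{C}ap's characterization of correspondence spaces \cite{Cap}. The recursion in Lemma \ref{L:key} is related to the polynomial formula for invariant sections along $\fsl_2$-curves in \cite[\S3.1]{MN}. The comparison of trajectories with the flat model in Section \ref{S:smooth} comes from \cite{NO,FM,CMa}.

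Section \ref{S:prelim} collects the background and the facts we need about the flat model. Section \ref{S:isotropy} contains the main argument, which is applied in Section \ref{S:normal} to prove Theorem \ref{T:A}(i) and Theorem \ref{T:B}. Section \ref{S:smooth} completes the proofs of Theorems \ref{T:A} and \ref{T:C}. In Section \ref{S:outlook} we discuss sharpness and what remains open.

\medskip
\noindent{\bf Conventions:} $M$ is connected and smooth means $C^\infty$. Geometries are not assumed regular or normal. Lie algebras are real, and $G$ is called simple if $\fg$ is. Complex geometries are regarded as real analytic ones, which preserves simplicity. We assume $G\subset\Aut(\fg)$. This is harmless, since dividing $\cG$ by $P\cap\ker\Ad$ changes neither the curvature nor the maps induced on $M$.

\section{Parabolic geometries and the flat model}\label{S:prelim}

\subsection{Generalities}

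We refer to \cite[\S\S1.5, 3.1]{CS} for the following standard facts. A subalgebra $\fq\supseteq\fp$ is parabolic. It is its own normalizer, and its nilradical $\fq_+$ is its orthogonal space for the Killing form $B$. A \emph{grading element} of $\fq$ is an element $Z\in\fq$ that acts as multiplication by $i$ on the $i$-th quotient of the filtration of $\fg$ defined by $\fq$. The grading elements form an affine space
\[
\cZ(\fq)=Z+\fq_+,
\]
which is preserved by every automorphism of $\fg$ that preserves $\fq$. (For $\fq=\fg$ it is $\{0\}$.) Their centralizers are the Levi subalgebras of $\fq$. Each $Z\in\cZ(\fq)$ gives a decomposition $\fg=\fq_-\oplus\fq$, where $\fq_-$ is the sum of the negative eigenspaces of $\ad Z$. We also use the following remark.
\begin{equation}\label{E:gen}
\parbox{0.82\textwidth}{For a nontrivial $\bbZ$-grading of a simple Lie algebra, the components of nonzero degree generate the whole algebra.}
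\end{equation}
Indeed, the subalgebra that they generate is an ideal.

Let $(\cG\stackrel{\pi}{\to}M,\omega)$ be a geometry of type $(G,P)$. For $X\in\fg$ put $\wt X=\omega^{-1}(X)$, and let $\exp_uX$ be the image of $u$ under the time-one flow of $\wt X$. The curvature function $\kappa:\cG\to\bigwedge^2\fg^*\otimes\fg$ satisfies
\begin{equation}\label{E:bracket}
[\wt X,\wt Y]=\wt{[X,Y]}-\omega^{-1}(\kappa(X,Y)),\qquad \kappa(A,\cdot)=0\quad(A\in\fp).
\end{equation}
A function $f$ on $\cG$ with values in a $P$-module is \emph{equivariant} if $f(up)=p^{-1}\cdot f(u)$. Then $\wt Af=-A\cdot f$ for $A\in\fp$. The function $\kappa$ is equivariant.

A \emph{local automorphism} is a $P$-equivariant diffeomorphism $\varphi$ between preimages of open subsets of $M$ that preserves $\omega$. If its base map $\underline\varphi$ fixes $x=\pi(u)$, then $\varphi(u)=up$ for a unique $p\in P$, the \emph{isotropy} of $\varphi$ at $u$. The map $R_{p^{-1}}\circ\varphi$ fixes $u$ and sends $\wt X$ to $\wt{\Ad_pX}$, so
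\begin{equation}\label{E:exp}
\varphi(\exp_uX)=\exp_u(\Ad_pX)\,p\qquad\text{for small }X\in\fg .
\end{equation}
Thus $p$ determines the germ of $\varphi$, and $d_x\underline\varphi$ is given by the action of $p$ on $\fg/\fp$. A \emph{symmetry} is a $P$-invariant vector field $\xi$ with $\cL_\xi\omega=0$, or its projection $\bX$. If $\xi\neq0$, then $\xi$ vanishes nowhere on $\cG$. If $\xi$ has isotropy $A$, its time-$t$ flow is defined over a neighbourhood of $x$ and has isotropy $e^{tA}$.

\begin{lemma}\label{L:top}
Under the hypotheses of Theorem \ref{T:A}, there is a local automorphism with isotropy $e^E$ over $x$, where $E$ is attracting.
\end{lemma}

\begin{proof}
Suppose $p\in P$ acts trivially on $\fg/\fp$. Fix a grading element of $\fp$ and write $p=g_0e^E$, where $g_0$ preserves the grading and $E\in\fp_+$. Passing to the associated graded space of $\fg/\fp$, we see that $g_0$ is trivial in negative degrees. By duality it is trivial in positive degrees, so $g_0=1$ by \eqref{E:gen}. Then $\ad E=\log p$ vanishes on $\fg/\fp$, whence $\fn(E)\subset[E,\fg]\subset\fp$. So $E$ is attracting unless $p=1$. This settles the case of an automorphism. For a symmetry with isotropy $A\ne0$, apply this to all $e^{tA}$. It follows that $A$ lies in $\fp_+$ and is attracting, and we take the time-one flow.
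\end{proof}

\subsection{Adapted \texorpdfstring{$\fsl_2$}{sl2}-triples}

An $\fsl_2$-triple $(E_0,H,F)$ satisfies $[H,E_0]=2E_0$, $[H,F]=-2F$ and $[E_0,F]=H$. For a finite-dimensional module $V$, let $V[j]$ be the $j$-eigenspace of $H$, and define $V[\ge j]$ and $V[\le j]$ accordingly. Recall that $\ker E_0\subset V[\ge0]$. For $j\ge0$, the maps $E_0^j:V[-j]\to V[j]$ and $F^j:V[j]\to V[-j]$ are bijective, and $E_0:V[j]\to V[j+2]$ is onto.

We need a triple with $H\in\fp$. We obtain one at the cost of replacing the given nilpotent element by its leading term.

\begin{lemma}\label{L:triple}
Let $0\neq E\in\fp$ be nilpotent. There is an $\fsl_2$-triple $(E_0,H,F)$ such that
\[
E_0,H\in\fp,\qquad \fg[\ge1]=\fn(E),\qquad E=\Ad_nE_0\ \text{ for some }n\in\exp\fn(E).
\]
In particular $E-E_0\in\fg[\ge3]$, and $\ker E\subset V[\ge0]$ in every finite-dimensional $\fg$-module $V$.
\end{lemma}

\begin{proof}
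Take a Jacobson--Morozov triple $(E,H',F')$ and put $\fn=\fn(E)$. The space $\fn^\perp$ is the sum of the non-negative eigenspaces of $\ad H'$. If $Y\in\fp_+\cap\fn^\perp$, then $\ad Y$ is nilpotent and preserves the decreasing filtration defined by these eigenvalues. On each quotient of the filtration, $\ad H'$ is scalar and $\ad Y$ is traceless. Hence $B(H',Y)=0$, and so
\[
H'\in(\fp_+\cap\fn^\perp)^\perp=\fp+\fn .
\]
Choose $H\in\fp\cap(H'+\fn)$. Since $\ad H'$ is invertible on $\fn$, the components of $H-H'$ can be removed by conjugation, one degree at a time. Thus $H=\Ad_{n^{-1}}H'$ with $n\in\exp\fn$. Put $E_0=\Ad_{n^{-1}}E$ and $F=\Ad_{n^{-1}}F'$. Then $\fg[\ge1]=\Ad_{n^{-1}}\fn=\fn$, and $E_0$ is the component of $E=\Ad_nE_0$ in $\fg[2]$. As $\fp$ is $\ad H$-stable, $E_0\in\fp$. Finally, $\ker E=n\ker E_0\subset V[\ge0]$.
\end{proof}

We call such a triple \emph{adapted} to $E$.

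\subsection{The flat model}\label{S:model}

Let $G$ be simple. Let $v$ span the line $\bigwedge^{\dim\fp}\fp\subset\bigwedge^{\dim\fp}\fg$, and let $V$ be the $\fg$-module generated by $v$. The stabilizer of $[v]$ has Lie algebra $\fp$. Hence the orbit $\cO\subset\bbP(V)$ of $o=[v]$ under the identity component of $G$ is a compact connected analytic submanifold, which we identify with $G/P$ near $o$. It is not contained in a hyperplane.

\begin{lemma}\label{L:model}
Let $0\ne E\in\fp$ be nilpotent, and let $m\geq1$ be maximal with $E^mV\ne0$. Then $E$ is attracting if and only if $v\in E^mV$. In that case there is $[y_0]\in\cO$ with $E^my_0=v$.
\end{lemma}

\begin{proof}
Take an adapted triple. Then $m$ is the largest eigenvalue of $H$ on $V$, we have $E^mV=nV[m]=V[m]$, and $v$ is an eigenvector of $H$. As $\fn(E)$ consists of nilpotent elements, $E$ is attracting if and only if $\fn(E)v=0$. This holds if $v\in V[m]$. Conversely, if it holds, then $V=U(\fg[\le0])v$, so $v$ has the largest weight $m$. In that case $E^m(ne^Fv)=nE_0^me^Fv=m!\,v$.
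\end{proof}

If $E^my\ne0$, then $e^{tE}[y]\to[E^my]$ as $t\to\pm\infty$. So $E$ is attracting exactly when $o$ is one of the limits of generic trajectories, which explains the name.

\section{Curvature jets and isotropy}\label{S:isotropy}

\subsection{Formulation of the main result}

In this section $G$ is semisimple. Fix $u\in\cG$, put $x=\pi(u)$, and define
\[
\fq=\fq_u=\{X\in\fg \mid \text{the function $\kappa(X,Y)$ vanishes to infinite order at $u$ for all $Y\in\fg$}\}.
\]
Thus $\fq=\fg$ if and only if $j^\infty_x\kappa=0$.

\begin{lemma}
The space $\fq$ is a parabolic subalgebra containing $\fp$.
\end{lemma}

\begin{proof}
The vector fields vanishing to infinite order at $u$ form an ideal in the Lie algebra of all vector fields. Write $\equiv$ for congruence modulo this ideal. By \eqref{E:bracket}, $\fp\subset\fq$, and $X\in\fq$ if and only if $[\wt X,\wt Y]\equiv\wt{[X,Y]}$ for all $Y$. If $X_1,X_2\in\fq$ and $X=[X_1,X_2]$, then
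\[
[\wt X,\wt Y]\equiv[[\wt X_1,\wt X_2],\wt Y]=[\wt X_1,[\wt X_2,\wt Y]]-[\wt X_2,[\wt X_1,\wt Y]]\equiv\wt{[X,Y]}.\qedhere
\]
\end{proof}

Every $p\in P$ has a Jordan decomposition $p=p_se^E$ in the algebraic group $\Aut(\fg)$, where $p_s$ is semisimple and $E\in\fg$ is nilpotent and fixed by $p_s$. A subspace of $\fg$ preserved by $p$ is preserved by $p_s$ and $\ad E$. In particular $E\in\fp$. A tensor on $\fg$ fixed by $p$ is annihilated by $E$.

\begin{thm}\label{T:main}
Let $p=p_se^E$ be the isotropy at $u$ of a local automorphism $\varphi$.
\begin{enumerate}
\item[(a)] If $E\ne0$ and $(E_0,H,F)$ is adapted to $E$, then $F\in\fq$.
\item[(b)] The element $p$ fixes a grading element of $\fq$.
\item[(c)] The isotropy at $u$ of any symmetry vanishing at $x$ commutes with a grading element of $\fq$.
\end{enumerate}
\end{thm}

\subsection{The fundamental derivative}

For an equivariant function $f:\cG\to W$, define $D^kf:\cG\to(\fg^*)^{\otimes k}\otimes W$ by
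\[
(D^kf)(X_1,\dots,X_k)=\wt X_1\cdots\wt X_kf .
\]
These functions are equivariant, and they all vanish at $u$ if and only if $f$ vanishes to infinite order there. Since $\varphi$ preserves each $\wt X$ and $\varphi(u)=up$, we have
\begin{equation}\label{E:inv}
f\circ\varphi=f\quad\Longrightarrow\quad p\cdot D^kf(u)=D^kf(u)\ \text{ for all }k\ge0 .
\end{equation}
Taking $f=\kappa$ shows that $p$ preserves $\fq$.

The next lemma is the core of the paper. By a \emph{tensor module} we mean a finite direct sum of $\Aut(\fg)$-invariant spaces of tensors on $\fg$.

\begin{lemma}\label{L:key}
Let $(E_0,H,F)$ be adapted to a nonzero nilpotent $E\in\fp$. Let $L$ and $T$ be tensor modules, and let $0\ne\Omega\in L$ satisfy $E\Omega=0$ and $H\Omega=a\Omega$ with $a>0$. Let $f:\cG\to L\otimes T$ be smooth and equivariant. Suppose that for every $k\ge0$ the tensor $D^kf(u)$ is annihilated by $E$ and has the form
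\[
D^kf(u)=\Omega\otimes\Phi_k,\qquad \Phi_k\in T_k:=(\fg^*)^{\otimes k}\otimes T .
\]
Then $\Phi_k=0$ for all $k$.
\end{lemma}

\begin{proof}
Suppose not. We have $E\Phi_k=0$, so $\Phi_k\in T_k[\ge0]$ by Lemma \ref{L:triple}. Let $\mu\ge0$ be the least integer occurring as an $H$-weight in any of the $\Phi_k$, and let $\Psi_k$ be the component of $\Phi_k$ in $T_k[\mu]$. As $E-E_0\in\fg[\ge3]$, the component of weight $\mu+2$ of the equation $E\Phi_k=0$ reads
\begin{equation}\label{E:lead}
E_0\Psi_k=0\qquad\text{for all }k\geq 0.
\end{equation}
Fix $k$ with $\Psi_k\ne0$. Regard $T_{k+j}$ as the space of $j$-linear maps from $\fg$ to $T_k$, using the first $j$ arguments, and write $F^{(i)}$ for $i$ consecutive arguments equal to $F$. Put
\[
w_j=\Psi_{k+j}(F^{(j)})\in T_k[\mu-2j],\qquad\text{so that } w_0=\Psi_k\ne0,\quad E_0w_0=0 .
\]
For $j\ge1$, \eqref{E:lead} and $[E_0,F]=H$ give
\begin{equation}\label{E:Ew}
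E_0w_j=\sum_{i=0}^{j-1}\Psi_{k+j}(F^{(j-1-i)},H,F^{(i)}).
\end{equation}

Since $H\in\fp$, we have $[\wt H,\wt F]=-2\wt F$ with no curvature term, and $\wt H(D^kf)=-H\cdot D^kf$. Therefore
\[
\wt F^{\,j-1-i}\wt H\wt F^{\,i}(D^kf)=\wt F^{\,j-1}(\wt H-2i)(D^kf)=-(H+2i)\cdot\wt F^{\,j-1}(D^kf).
\]
Evaluate this at $u$ and cancel $\Omega$. We obtain the following identity in $T_k$:
\[
\Phi_{k+j}(F^{(j-1-i)},H,F^{(i)})=-(H+a+2i)\cdot\Phi_{k+j-1}(F^{(j-1)}).
\]
Its component of weight $\mu-2(j-1)$ is
\[
\Psi_{k+j}(F^{(j-1-i)},H,F^{(i)})=-\bigl(\mu-2(j-1)+a+2i\bigr)\,w_{j-1}.
\]
Substituting in \eqref{E:Ew} and summing over $i$ yields
\[
E_0w_j=-j\,(\mu+a-j+1)\,w_{j-1}.
\]
Because $a>0$, the coefficient is nonzero for $1\le j\le\mu+1$. Hence $E_0^{\mu+1}w_{\mu+1}$ is a nonzero multiple of $w_0$. So $w_{\mu+1}\neq0$ and $E_0^{\mu+2}w_{\mu+1}=0$. But $w_{\mu+1}$ lies in $T_k[-\mu-2]$, on which $E_0^{\mu+2}$ is injective. This is a contradiction.
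\end{proof}

\subsection{A tractor-valued volume form}

\begin{proof}[Proof of Theorem \ref{T:main}]
There is nothing to prove if $\fq=\fg$, so let $d=\dim\fg/\fq>0$.

(a) The $d$-forms on $\fg$ that vanish upon insertion of any element of $\fq$ form a $\fq$-stable line. Let $\Omega\in\bigwedge^d\fg^*$ span it. The nilpotent elements $E,E_0\in\fq$ annihilate $\Omega$, and $H\Omega=a\Omega$ for some $a$. Thus $\Omega$ is a highest weight vector for the triple, and $a\ge0$.

Fix $N\ge0$. For $X\in\fg$, let $\alpha(X)$ be the function on $\cG$ whose value is the collection of multilinear maps
\[
(X_1,\dots,X_k,Y)\longmapsto \wt X_1\cdots\wt X_k\bigl(\kappa(X,Y)\bigr),\qquad 0\le k\le N .
\]
This defines an equivariant, $\varphi$-invariant function $\alpha:\cG\to\fg^*\otimes W$, where $W$ is a tensor module. As $N$ grows, the kernels of the linear maps $\alpha|_u:\fg\to W$ decrease, and their intersection is $\fq$. We choose $N$ so that the kernel equals $\fq$. Now define
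\[
f:\cG\to\textstyle\bigwedge^d\fg^*\otimes\bigwedge^dW,\qquad f(Y_1,\dots,Y_d)=\alpha(Y_1)\wedge\dots\wedge\alpha(Y_d).
\]
This function is equivariant and $\varphi$-invariant, so $E$ annihilates every $D^kf(u)$ by \eqref{E:inv}. If some $Y_i$ lies in $\fq$, then $\alpha(Y_i)$ vanishes to infinite order at $u$, and hence so does $f(Y_1,\dots,Y_d)$. Therefore every $D^kf(u)$ has the form $\Omega\otimes\Phi_k$. On the other hand $f(u)\neq0$, because $\alpha|_u$ has rank $d$.

Lemma \ref{L:key} now forces $a=0$. Hence $F\Omega=0$, so $F$ normalizes the kernel $\fq$ of $\Omega$. This gives $F\in\fq$.

(b) We first show that $\cZ^E=\{Z\in\cZ(\fq)\mid[E,Z]=0\}$ is nonempty. We may assume $E\neq0$. By (a), an adapted triple spans a subalgebra $\fs\subset\fq$. For $Z\in\cZ(\fq)$, the $\fs$-module $\bbR Z+\fq_+$ contains $\fq_+$ with trivial quotient. By complete reducibility, some $Z_0\in\cZ(\fq)$ commutes with $\fs$. Then
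\[
[E,Z_0]=[E-E_0,Z_0]\in\fq_+[\ge3].
\]
As $\fq_+$ is an $\fs$-module, $\ad E_0:\fq_+[j]\to\fq_+[j+2]$ is onto for $j\geq1$. By descending induction on the weight, $\ad E:\fq_+[\ge1]\to\fq_+[\ge3]$ is onto. So there is $Y\in\fq_+$ with $Z_0+Y\in\cZ^E$.

The nonempty affine space $\cZ^E$ is preserved by $p_s$. Since $p_s$ is semisimple, the projection of $\fg$ onto $\ker(p_s-1)$ along $\im(p_s-1)$ is a polynomial in $p_s$ whose coefficients sum to $1$. This projection therefore preserves $\cZ^E$, and any point of $\cZ^E$ in its image is fixed by $p$.

(c) If $A$ is the isotropy, apply (b) to $e^{tA}$. For small $t\neq0$, the fixed space of $e^{t\ad A}$ is $\ker\ad A$.
\end{proof}

\section{Jet-determination and normal forms}\label{S:normal}

\subsection{Vanishing of the curvature to infinite order}

\begin{prop}\label{P:formal}
Let $G$ be simple. If a local automorphism has isotropy $e^E$ at $u$ and $E$ is attracting, then $\kappa$ vanishes to infinite order at $u$.
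\end{prop}

\begin{proof}
Take an adapted triple. The subalgebra $\fq_u$ contains $\fg[\ge1]=\fn(E)\subset\fp$, and it contains $F$ by Theorem \ref{T:main}(a). Hence it contains $\fg[-j]=(\ad F)^j\fg[j]$ for all $j\ge1$. By \eqref{E:gen}, $\fq_u=\fg$.
\end{proof}

Together with Lemma \ref{L:top}, this proves Theorem \ref{T:A}(i), and hence 1-jet determinacy for all non-flat analytic geometries.

\subsection{Linearization at fixed points}

\begin{proof}[Proof of Theorem \ref{T:B}]
Part (i) is Theorem \ref{T:main}(c). For the other parts, let $\varphi$ be a local automorphism with isotropy $p$. Choose a grading element of $\fq=\fq_u$ fixed by $p$. The corresponding decomposition $\fg=\fq_-\oplus\fq$ is $p$-invariant. For a symmetry with isotropy $A$, one grading element serves all $p=e^{tA}$, so the charts below work for the whole flow.

(ii) Here $\fq=\fp$. The map $X\mapsto\pi(\exp_uX)$, for small $X\in\fq_-$, is a chart centred at $x$. By \eqref{E:exp}, $\underline\varphi$ is given in this chart by the linear map $\Ad_p|_{\fq_-}$. The last claim holds because no nonzero element of $\fp_+$ commutes with a grading element of $\fp$.

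(iii) By analyticity, $\kappa(Y,\cdot)=0$ near $u$ for all $Y\in\fq$. By \eqref{E:bracket}, $Y\mapsto\wt Y$ is then a homomorphism from $\fq$ to vector fields near $u$. It integrates to a local right action $*$ of a group $Q\subset G$ with Lie algebra $\fq$, and this extends the local action of $P$. Define
\[
\Theta(e^Xq)=(\exp_uX)*q\qquad\text{for small $X\in\fq_-$ and $q\in Q$ near $1$.}
\]
This is an analytic diffeomorphism from a neighbourhood of $1\in G$ onto a neighbourhood of $u$. It commutes with the local right actions of $P$, so it descends to a germ of a diffeomorphism $\underline\Theta:(G/P,o)\to(M,x)$.

The map $\psi=R_{p^{-1}}\circ\varphi$ fixes $u$ and sends each $\wt X$ to $\wt{\Ad_pX}$. Hence
\[
\psi(\Theta(e^Xe^Y))=\Theta(e^{\Ad_pX}e^{\Ad_pY})\qquad\text{for small }X\in\fq_-,\ Y\in\fq .
\]
That is, $\psi(\Theta(g))=\Theta(pgp^{-1})$ for $g$ near $1$. Projecting to $M$ gives $\underline\varphi\circ\underline\Theta=\underline\Theta\circ p$.
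\end{proof}

\section{Application: Rigidity results for smooth geometries}\label{S:smooth}

In this section $G$ is simple, and we use the notation $V,v,\cO,m$ of \S\ref{S:model}. The Maurer--Cartan form of $G$ is $\omega_G$.

\subsection{Attracting isotropy}

We prove Theorem \ref{T:C}(i). By Lemma \ref{L:top}, this also completes the proof of Theorem \ref{T:A}. The idea is that the iterates of the automorphism distort tensors at most polynomially, while by Proposition \ref{P:formal} the curvature decays faster than any power along an orbit that converges to an attracting fixed point.

\begin{proof}[Proof of Theorem \ref{T:C}(i)]
Let $\varphi(u)=ue^E$. In view of Proposition \ref{P:formal}, it remains to find the flat open set.

\emph{Step 1: a family of trajectories.} Take $y_0$ as in Lemma \ref{L:model}. Let $S\subset\cO$ be a small coordinate ball centred at $[y_0]$, and let $\Sigma=S\times(-\epsilon,\epsilon)$. We use the same letter for a point of $S$ and a vector representing it. Define
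\[
c(y,s)=\Bigl[\sum_{j=0}^m\frac{s^{m-j}}{j!}E^jy\Bigr].
\]
For $s\ne0$ this is $e^{E/s}y$. Since $E^my\neq0$ on $S$ and $\cO$ is closed, $c$ is a smooth map $\Sigma\to\cO$, with $c(y_0,0)=o$. Composing it with a local section of the orbit map, we lift it to a smooth map $g:\Sigma\to G$ with $g(y_0,0)=1$.

Join $(y_0,0)$ to each $(y,s)\in\Sigma$ by the \emph{standard path}, which runs radially to $(y,0)$ and then along $\{y\}\times(-\epsilon,\epsilon)$. Define $\hat g:\Sigma\to\cG$ by requiring that $\hat g(y_0,0)=u$ and that $\hat g^*\omega=g^*\omega_G$ along standard paths. These are ordinary differential equations depending smoothly on $y$. So for small $S$ and $\epsilon$, the map $\hat g$ exists, is smooth, and takes values in the domains of $\varphi$ and $\varphi^{-1}$.

\emph{Step 2: comparison with the model.} On $\Sigma_+=S\times[0,\epsilon)$ put $\rho(y,s)=(y,\frac s{1+s})$. This map takes standard paths to reparametrized standard paths, and $e^Ec=c\circ\rho$. Hence
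\begin{equation}\label{E:h}
e^Eg=(g\circ\rho)\,h,
\end{equation}
where $h$ takes values in the stabilizer of $o$ and $h(y_0,0)=e^E$. As $\Sigma_+$ is connected, $h$ takes values in $P$. We claim that
\begin{equation}\label{E:compare}
\varphi\circ\hat g=(\hat g\circ\rho)\,h\qquad\text{on }\Sigma_+ .
\end{equation}
Both sides equal $ue^E$ at $(y_0,0)$. Along a standard path, the left side pulls $\omega$ back to $g^*\omega_G$. The right side pulls it back to $\Ad_{h^{-1}}(g\circ\rho)^*\omega_G+h^*\omega_G$, which equals $g^*\omega_G$ by \eqref{E:h}. Uniqueness for ordinary differential equations gives \eqref{E:compare}.

\emph{Step 3: the curvature vanishes along $\hat g$.} At $s=0$, equations \eqref{E:h} and \eqref{E:compare} say that $\varphi$ has isotropy $\exp(E_y)$ at $\hat g(y,0)$, where $E_y=\Ad_{g(y,0)^{-1}}E$. Since $g(y,0)v\in E^mV$, we have $v\in E_y^mV$ and $E_yv=0$. So $E_y$ lies in $\fp$, and it is attracting by Lemma \ref{L:model}. By Proposition \ref{P:formal}, $\kappa$ vanishes to infinite order at every point $\hat g(y,0)$.

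Consider $K=g\cdot(\kappa\circ\hat g):\Sigma\to\bigwedge^2\fg^*\otimes\fg$. For fixed $y$ we have just shown that $K(y,s)=O(|s|^N)$ for every $N$. Since $\kappa$ is equivariant and $\varphi$-invariant, \eqref{E:h} and \eqref{E:compare} give $K=e^{-E}\cdot(K\circ\rho)$ on $\Sigma_+$. Iterating,
\[
K(y,s)=e^{-kE}\cdot K\Bigl(y,\frac{s}{1+ks}\Bigr),\qquad k=1,2,\dots
\]
The operators $e^{-kE}$ grow polynomially in $k$, so letting $k\to\infty$ gives $K=0$ on $\Sigma_+$. The same argument, with $\varphi^{-1}$ and $s\mapsto\frac{s}{1-s}$, applies to $s\le0$. Thus $\kappa\circ\hat g=0$.

\emph{Step 4: openness.} By Step 3, $\hat g^*\omega$ satisfies the Maurer--Cartan equation on the simply connected manifold $\Sigma$. It therefore equals $g_1^*\omega_G$ for a map $g_1:\Sigma\to G$ with $g_1(y_0,0)=1$. Integrating along standard paths shows that $g_1=g$. So $\hat g^*\omega=g^*\omega_G$ in all directions.

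For $s\ne0$, the map $y\mapsto c(y,s)=e^{E/s}y$ is a local diffeomorphism, so $g^*\omega_G$ is onto modulo $\fp$. Hence $\pi\circ\hat g$ is a submersion on $\{s\ne0\}$. The image $U$ of this set is open, the geometry is flat on $U$, and $x=\pi(\hat g(y_0,0))\in\overline U$.
\end{proof}

\subsection{Non-attracting isotropy}

For $0\neq E\in\fp$, let $\bE$ be the induced vector field on $G/P$. Define $\be:G\to\fg$ by $\be(g)=\Ad_{g^{-1}}E$.

\begin{lemma}\label{L:twist}
Let $\theta$ be a 1-form near $o\in G/P$ with $\theta|_o=0$ and $\cL_{\bE}\theta=0$. Then $\omega=\omega_G+\be\,\pi^*\theta$ is a Cartan connection over a neighbourhood of $o$. Its curvature form is $\be\,\pi^*d\theta$, and it has a symmetry with isotropy $E$ at $1\in G$.
\end{lemma}

\begin{proof}
The added term is horizontal and equivariant, and it vanishes over $o$. So $\omega$ is a Cartan connection near $o$. The formula for $d\omega+\frac12[\omega,\omega]$ follows from $d\be+[\omega_G,\be]=0$ and $[\be,\be]=0$. The right-invariant vector field generated by $E$ preserves $\omega_G$, $\be$ and $\pi^*\theta$.
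\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}(ii)]
By Lemma \ref{L:model}, there is a small ball $M\subset\cO$ around $o$ whose closure misses $\bbP(E^mV)$. Choose a Euclidean norm on $V$, and a linear form $\ell$ such that $\delta=\ell\circ E^m\ne0$. Then $\Delta=\{\delta=0\}$ is a nowhere dense analytic subset of $\cO$ containing $o$. On its complement define
\[
t([y])=\frac{\ell(E^{m-1}y)}{\delta(y)},\qquad z([y])=\frac{e^{-tE}y}{\delta(y)},\qquad r=|z|^2 .
\]
Since $E^{m+1}V=0$, we have $\bE t=1$, $\bE z=0$ and $\delta(z)=1$.

We claim that there is $c_0>0$ such that
\begin{equation}\label{E:est}
r([y])\ge c_0\,|\delta(y)|^{-2/m}\qquad\text{for }[y]\in M\setminus\Delta,\ |y|=1 .
\end{equation}
Below, $C$ denotes various constants. Write
\[
\frac{y}{\delta(y)}=e^{tE}z=\frac{t^m}{m!}E^mz+R,\qquad |R|\le C(1+|t|)^{m-1}|z| .
\]
The distance from $y$ to $E^mV$ is bounded below, so $|\delta(y)|^{-1}\le C|R|$. Both $|z|$ and $|E^mz|$ are bounded below, because $\delta(z)=1$. It follows that $|t|^m\le C|R|\le C(1+|t|)^{m-1}|z|$, and hence that $1+|t|\le C|z|$. Thus $|\delta(y)|^{-1}\le C|z|^m$, which is \eqref{E:est}.

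The functions $t$, $r$ and all their derivatives are quotients of analytic functions by powers of $\delta$. By \eqref{E:est}, the $\bE$-invariant form $\theta=e^{-r}dt$ therefore extends by zero to a smooth form on $M$. Off $\Delta$ we have $d\theta=-e^{-r}dr\wedge dt$. As $\bE t=1$ and $\bE r=0$, this vanishes only where $dr$ does. Finally, $r\to\infty$ along any analytic arc through $o$ that is not contained in $\Delta$. So $dr$ is not identically zero, and by analyticity it is nonzero on a dense set. Lemma \ref{L:twist} now gives the required geometry.
\end{proof}

\section{Discussion and outlook}\label{S:outlook}

\subsection{Higher-order fixed points}

For nilpotent isotropy, the constraint in Theorem \ref{T:B}(i) is the only one.

\begin{prop}\label{P:sharp}
Let $G$ be simple and let $0\ne E\in\fp$ be nilpotent. Then $E$ is the isotropy of a symmetry of some non-flat analytic geometry of type $(G,P)$ if and only if $E$ lies in a Levi subalgebra of a parabolic subalgebra $\fq$ with $\fp\subseteq\fq\subsetneq\fg$.
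\end{prop}

\begin{proof}
Necessity is Theorem \ref{T:B}(i). Conversely, suppose that $E$ commutes with a grading element of $\fq$. Then $\ad E$ preserves $\fq_-$. It is nilpotent there, and it is nonzero there by duality and \eqref{E:gen}. Hence $\dim\fq_-\ge2$, and $E$ annihilates some $0\ne\beta\in\bigwedge^2\fq_-^*$. Let $Q$ be the normalizer of $\fq$. In the exponential chart $\fq_-\to G/Q$ the element $E$ acts linearly, so it preserves the 1-form $\beta(X,dX)$. This form vanishes at the origin, and its differential vanishes nowhere. Pull it back by the local projection $G/P\to G/Q$ and apply Lemma \ref{L:twist}.
\end{proof}

If $\fp\subsetneq\fq$, then the standard Levi subalgebra of $\fq$ meets $\fp_+$ nontrivially. So for simple $G$, non-flat analytic geometries with a higher-order fixed point exist exactly when $\fp$ is not maximal. The path geometry of Kruglikov and The \cite[\S4.2]{KT} is a regular, normal example. We have not determined which of the isotropies in Proposition \ref{P:sharp} and Theorem \ref{T:C}(ii) can be realized by regular, normal geometries.

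\subsection{Linearization in the smooth category}

For maximal $\fp$, a non-linearizable symmetry forces $j^\infty_x\kappa=0$. It need not force a flat open set, even for conformal structures.

\begin{example}
On $\bbR^5$ consider the flat metric of signature $(3,2)$ and the Killing field
\[
g_0=dt^2+2\,da_1db_1+2\,da_2db_2,\qquad \bX=\partial_t-b_2\partial_{a_1}+b_1\partial_{a_2}.
\]
Embed $\bbR^5$ conformally in a quadric in $\bbP(\bbR^7)$ by
\[
[y_0:\dots:y_6]=[1:t:a_1:a_2:b_1:b_2:-\tfrac12t^2-a_1b_1-a_2b_2].
\]
Then $\bX$ is induced by $Ey=(0,y_0,-y_5,y_4,0,0,-y_1)$, and it vanishes at the point $o=[0:0:1:0:0:0:0]$ at infinity. The trajectory $[0:0:\lambda:0:0:-1:0]$ tends to $o$ as $\lambda\to\infty$. No nonconstant trajectory of a nilpotent linear field has a limit, so $\bX$ is not linearizable at $o$.

Since $E^3=0$ and $o\notin\bbP(E^2\bbR^7)$, the proof of \eqref{E:est} applies with $V=\bbR^7$, $m=2$, $\ell=-y_6$ and $\delta=y_0$. Here
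\[
r=1+(a_1+tb_2)^2+(a_2-tb_1)^2+b_1^2+b_2^2+(a_1b_1+a_2b_2)^2 .
\]
The metric $g=g_0+e^{-r}db_1^2$ is $\bX$-invariant. The metric $a_1^{-2}g_0$ extends smoothly to a neighbourhood of $o$, and by \eqref{E:est} so does $a_1^{-2}g$.

The fields $N=\partial_{b_1}-\frac12e^{-r}\partial_{a_1}$ and $Y=\partial_{a_2}$ span a totally null plane for $g$, and the Weyl and Riemann tensors agree on such a plane. The only nonconstant coefficient of $g$ is $g_{b_1b_1}=e^{-r}$, and $g^{b_1b_1}=0$. The coordinate formula for the Riemann tensor then gives, with a sign depending on conventions,
\[
W(N,Y,N,Y)=\pm\tfrac12\,\partial_{a_2}^2e^{-r}.
\]
This analytic function on $\bbR^5$ is not identically zero. So no nonempty open set is conformally flat.
\end{example}

Whether the conjugacy in Theorem \ref{T:B}(iii) holds for all smooth geometries is a question that we leave open. For maximal $\fp$, Theorem \ref{T:B}(ii) reduces it to points at which $j^\infty_x\kappa=0$.

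\subsection{The stability group}

Let $\fp$ be maximal and $j^\infty_x\kappa\ne0$. The group $\exp\fp_+$ acts freely on $\cZ(\fp)$. So by Theorem \ref{T:main}(b), the group of germs of automorphisms fixing $x$ embeds in the reductive group $P/\exp\fp_+$. The linearizing chart, however, depends on the automorphism. This cannot be avoided, since Ezhov \cite{Ez} constructed a non-spherical analytic hypersurface whose stability group is not linearizable as a whole.

\end{document}
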